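\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\operatorname{Re}}
\newcommand{\I}{\operatorname{Im}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}

\begin{document}

\title{Spectral instability of general shear flows\\ in a two-dimensional channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every nonzero analytic shear flow between two walls at rest is spectrally unstable for the Navier--Stokes equations at all sufficiently large Reynolds numbers $R$. No symmetry, sign, concavity or nondegeneracy is assumed. The result extends to $C^3$ profiles under one local condition, which holds in particular when there are finitely many inflection points. The growth rate is at least $R^{-3/7}$, up to a power of $\log R$. For nondegenerate profiles we also obtain the unstable band $R^{-1/7}\ll\alpha\ll R^{-1/11}$ and the asymptotics of the growth rate. The proof uses no Airy functions. We compute the spectrum at complex wave numbers, where the critical layers are inviscid, and return to real wave numbers by the maximum principle.
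\end{abstract}

\tableofcontents

\section{Introduction}

Since the work of Heisenberg, Tollmien and Lin, it has been understood that a small viscosity can destabilize a parallel flow near a wall \cite{Lin,DR}. The mechanism is believed to be universal: Grenier and Nguyen \cite[Chapter 1]{GN} formulate, for boundary layers, the claim that any shear profile becomes unstable at large Reynolds number. This paper addresses that claim in a channel with walls at rest.

Let $u_0=(U(z),0)$, $(x,z)\in\mathbb R\times[0,1]$, be a real shear flow with $U(0)=U(1)=0$, kept steady by the force $(-U''/R,0)$. The linearized equations are
\[
v_t+u_0\cdot\nabla v+v\cdot\nabla u_0+\nabla q=R^{-1}\Delta v,\qquad \nabla\cdot v=0,\qquad v|_{z=0,1}=0 .
\]
Solutions with stream function $\phi(z)e^{i\alpha(x-ct)}$, $\alpha>0$, are given by the Orr--Sommerfeld problem
\begin{equation}\label{OS}
\epsilon(\partial_z^2-\alpha^2)^2\phi=(U-c)(\partial_z^2-\alpha^2)\phi-U''\phi,\qquad \phi=\phi'=0\ \text{ at }z=0,1,
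\end{equation}
where $\epsilon=1/(i\alpha R)$. They grow at the rate $\alpha\I c$. Setting $\epsilon=0$ and keeping only the conditions $\phi(0)=\phi(1)=0$ gives the Rayleigh problem.

\bigskip
{\bf Inviscid unstable profiles.} We call $U$ \emph{inviscid unstable} if the Rayleigh problem has an eigenvalue with $\I c>0$ for some $\alpha>0$. It is classical that such an eigenvalue survives a small viscosity; see Lemma \ref{lem-Ray}.

\bigskip
{\bf Inviscid stable profiles.} Here viscosity has to create the instability. Grenier, Guo and Nguyen \cite{GGN} constructed growing modes for analytic profiles that are symmetric about the center line and have nonzero wall shear, for $\alpha$ between multiples of $R^{-1/7}$ and $R^{-1/11}$. Almog and Helffer \cite{AH} proved stability outside this range for a class of symmetric flows. For Poiseuille flow, Li, Wang and Zhang \cite{LWZ} established existence, uniqueness and transversality of both neutral branches, and Walters and Bassom \cite{WB} enclosed the critical Reynolds number. The associated bifurcations are studied in \cite{BGH,LWZ}. For boundary layers we refer to \cite{GGN2,BG}, and to Chen, Wu and Zhang \cite{CWZ}, who removed analyticity in that setting. Asymmetric channel profiles have been studied numerically \cite{KS}. To our knowledge, no general instability theorem is available for them, nor for channel profiles with reversed flow or vanishing wall shear.

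Our main result covers these situations.

\begin{theorem}\label{thm-main}
Let $U\in C^3([0,1])$ satisfy $U(0)=U(1)=0$ and $U\not\equiv0$. Assume that
\begin{equation}\tag{H}\label{H}
UU''\ge0\ \text{ in a neighborhood of each point where }U=U'=0 .
\end{equation}
Then there are $R_c$ and $K$ such that, for every $R\ge R_c$, problem \eqref{OS} has an eigenvalue $c$ at some $\alpha>0$ with
\[
\alpha\I c\ \ge\ R^{-3/7}(\log R)^{-K}.
\]
In particular, every nonzero analytic profile vanishing at the walls is unstable for all large $R$.
\end{theorem}

Condition \eqref{H} is empty when the zeros of $U$ are simple. It holds automatically at a zero of finite order of a smooth function, which gives the last assertion. It also holds whenever $[0,1]$ splits into finitely many intervals on which $U$ is convex or concave, so flat zeros and layers of fluid at rest are allowed. By Galilean invariance only $U(0)=U(1)$ matters. This equality cannot be dropped, since Couette flow is always stable \cite{Rom}; see also \cite{AH2}.

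We have not been able to remove \eqref{H}. For smooth $U$, the case left open is that of infinitely many inflection points accumulating at a zero of infinite order.

For nondegenerate profiles we can say which waves grow. Set
\[
\lambda_0=U'(0),\quad\lambda_1=U'(1),\quad \Lambda=\lambda_0-\lambda_1,\quad \Xi=\lambda_0^2+\lambda_1^2,\quad I=\int_0^1U^2,
\]
and, when $\lambda_0\lambda_1\ne0$, $\gamma=U''(0)/\lambda_0-U''(1)/\lambda_1$.

\begin{theorem}\label{thm-band}
Let $U\in C^3([0,1])$ vanish at the walls. Assume that its zeros are simple, that it is analytic near them, and that $\Lambda\neq0$. There is $A$ such that, for $AR^{-1/7}\le\alpha\le1/A$ and with $\theta=(\alpha^7R)^{-1/2}$, problem \eqref{OS} has an eigenvalue $c=\alpha^2I\Lambda^{-1}(1+\cO(\theta+\alpha))$ with
\begin{equation}\label{rate}
\alpha\I c=\frac{\Xi}{\sqrt{2|\Lambda|I}}\;\frac{1+\cO(\theta+\alpha)}{\sqrt{\alpha R}}+\cO(\alpha^5).
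\end{equation}
In particular $\alpha\I c\approx(\alpha R)^{-1/2}$ for all $\alpha\in[AR^{-1/7},A^{-1}R^{-1/11}]$. If moreover $U>0$ on $(0,1)$, the term $\cO(\alpha^5)$ can be replaced by $(\pi\gamma I^2\Lambda^{-3}+o(1))\alpha^5$ as $\alpha\to0$.
\end{theorem}

This is the band of \cite{GGN}, without symmetry. If $U>0$ inside and $\gamma<0$, the mode becomes stable at
\[
\alpha^{11}R=\frac{\Xi^2\Lambda^5}{2\pi^2\gamma^2I^5}\,(1+o(1)).
\]
For Poiseuille flow, in half-width units, this is Lin's upper branch $R^{1/3}\simeq8.44\,\alpha^{-11/3}$. If instead $\gamma>0$, the mode remains unstable up to a fixed wave number. We do not locate the lower neutral curve.

Some ingredients of the proof are classical: the use of displacement and pressure as unknowns, the long wave expansion, and the destabilizing phase of the wall layer \cite{Lin,DR}. The complex path used for Theorem \ref{thm-band} goes back to Lin. J\'ez\'equel and Wang \cite{JW} developed it rigorously for phase speeds away from the wall values of $U$. Our use of the maximum principle is in the spirit of Vesentini's theorem on the subharmonicity of the spectral radius \cite{Ves}.

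\bigskip\noindent
{\bf Notation.} We write $f\lesssim g$ or $f=\cO(g)$ for $|f|\le Cg$, and $f\approx g$ when both $f\lesssim g$ and $g\lesssim f$. The dependence of $C$ is specified in Section \ref{sec-adm}. Roots and logarithms are principal.

\section{Strategy of proof}

\subsection{Slow and fast unknowns}

From now on $c$ denotes the phase speed of \eqref{OS} increased by $i\alpha/R$, so that the growth rate is $\alpha\I c-\alpha^2/R$. With $a=\alpha^2$ and $V=U-c$, the equation reads
\begin{equation}\label{OS2}
\phi''=a\phi+\omega,\qquad \epsilon\omega''=V\omega-U''\phi .
\end{equation}
Introduce the slow unknowns
\[
\xi=\frac\phi V-\frac{\epsilon\omega}{V^2},\qquad p=V\phi'-U'\phi-\epsilon\omega' .
\]
Differentiating, we find that \eqref{OS2} is equivalent to
\begin{gather}
\xi'=\frac p{V^2}+\frac{2\epsilon U'\omega}{V^3},\qquad p'=aV^2\xi+a\epsilon\omega,\label{slow0}\\
\epsilon\omega''=V\omega-U''\Big(V\xi+\frac{\epsilon\omega}V\Big).\label{fast}
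\end{gather}
The boundary conditions become
\begin{equation}\label{bc}
p+\epsilon\omega'=0,\qquad c^2\xi+\epsilon\omega=0\qquad\text{at }z=0,1 .
\end{equation}
For $\epsilon=0$, system \eqref{slow0} with $\xi(0)=\xi(1)=0$ is the Rayleigh problem.

\subsection{Zeros of the profile}

A connected component of $\{U=0\}$ is either a simple zero or consists of points where $U'=0$. In the second case we call it \emph{degenerate}. By \eqref{H}, $U^2$ is convex near a degenerate component. Hence the components are isolated, and so finite in number. We enclose them in disjoint closed intervals, which are relative neighborhoods. On the interval around a simple zero we require $U'\ne0$. On the interval around a degenerate component we require $UU''\ge0$, so that $|U|$ is convex and increases away from the component.

The \emph{nodes} $0=z_0<\dots<z_n=1$ are the two walls, together with one point in each degenerate component that contains no wall. A node is degenerate or simple according to its component; only walls can be simple nodes. In the $k$th \emph{cell} $[z_{k-1},z_k]$ we fix a point $y_k$ outside the above intervals. It cuts the cell into two \emph{half-cells}. We put $y_0=0$, $y_{n+1}=1$ and $I_k=\int_{z_{k-1}}^{z_k}U^2>0$.

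\subsection{Admissible parameters}\label{sec-adm}

We solve the equations along a path $\Gamma$ from $0$ to $1$. Let $\eta,\kappa\in(0,1]$, and assume $\kappa\eta\le|c|\le\eta/\kappa$ and $|a|\le\eta/\kappa$. Two settings will be used.

\medskip\noindent
(R) Here $\Gamma=[0,1]$ and $\I c\ge\kappa\eta$. Either $\epsilon=1/(i\alpha R)$ with $\alpha$ \emph{complex} and $|\arg\alpha|\le\pi/4$, or $\epsilon=0$ and $a$ is any complex number of the above size.

\medskip\noindent
(C) Here $U$ is as in Theorem \ref{thm-band}, $\alpha>0$, $\eta$ is small, and $|\I c|\le\kappa|c|$ with $\kappa$ small and fixed. The path is
\[
z(t)=t-i\beta\chi(t)\,t(1-t)U'(t),\qquad 0\le t\le1 .
\]
The constant $\beta>0$ is small. The cutoff $0\le\chi\le1$ equals $1$ near the zeros of $U$, and is supported inside the intervals around them, in the region where $U$ is analytic. Solutions of \eqref{OS2} are holomorphic there, so the deformation does not change the eigenvalues.

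\medskip
For $\epsilon\ne0$ define
\[
\mu=\sqrt{V/\epsilon},\qquad m=\mu(0)=\mu(1)=\sqrt{-i\alpha Rc},\qquad r=-\frac1{mc^2},\qquad\theta=\frac{|\epsilon|^{1/2}}{\eta^{3/2}} .
\]
For $\epsilon=0$ set $1/m=r=\theta=0$. \emph{Implicit constants are bounded by $C\kappa^{-C}$, and ``small'' means smaller than $\kappa^C/C$, where $C$ depends only on $U$ and $\Gamma$.} Thus $|m|\approx1/(\theta\eta)$ and $|r|\approx\theta/\eta$. In both settings we have, on $\Gamma$,
\begin{equation}\label{adm}
\begin{gathered}
|V|\approx|U|+\eta,\qquad|\arg(iV)|\le\tfrac{2\pi}3,\\
\R(\mu\,dz)\ge\tfrac14|\mu|\,|dz|,\qquad\int_\Gamma\frac{|U'|}{|V|^3}\,|dz|\lesssim\eta^{-2}.
\end{gathered}
\end{equation}
Indeed, in (R) we have $|\arg(iV)|<\pi/2$ and $|\arg\mu|\le3\pi/8$, and $U$ is piecewise monotone near its zeros. In (C), Taylor's formula gives
\[
\I U(z(t))\le-\tfrac\beta2\,\chi(t)\,t(1-t)U'(t)^2 .
\]
Therefore $|U|\approx t(1-t)$ on $\Gamma$, and $-\I U\gtrsim|U|$ near the zeros, with constants independent of $\kappa$. For $\kappa$ small this yields $|V|\approx|U|+\eta$ and $\I V\le|V|/2$. Hence $|\arg\mu|\le\pi/3$, while $|\arg z'(t)|\le\pi/12$ for $\beta$ small.

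\subsection{Outline of the construction}

In Section \ref{sec-fast} we eliminate $\omega$. Up to errors $\cO(\theta^2)$, viscosity only replaces the condition $\xi=0$ at the walls by $\xi=\pm rp$. In Sections \ref{sec-Ray} and \ref{sec-slow} we reduce the slow system to an $n\times n$ matrix, with one unknown per cell. Section \ref{sec-disp} studies its determinant and distinguishes three cases.
\begin{itemize}
\item With two or more degenerate nodes, $U$ is inviscid unstable. This follows from Harnack's inequality.
\item With no degenerate node and $\Lambda=0$, either $U$ is inviscid unstable, or there is a viscous mode whose speed is roughly $(\alpha R)^{-1/5}$.
\item In all other cases there is a Tollmien--Schlichting wave. Its speed lies too close to the real axis for (R) to apply, and we reach it from complex values of $\alpha$.
\end{itemize}

\section{Elimination of the fast modes}\label{sec-fast}

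Let $X$ be the space of pairs $u=(\xi,p)$ that are continuous on each closed half-cell of $\Gamma$, with the norm
\[
\|u\|=\|V\xi\|_\infty+\eta^{-1}\|p\|_\infty .
\]

\begin{proposition}\label{prop-fast}
Let $\theta$ be small. There are functions $f_1,f_2$ and numbers $g_0,g_1$, linear in $u\in X$ and analytic in $(\alpha,c)$, with
\begin{equation}\label{fg}
\|f_1\|_{L^1}+|g_0|+|g_1|\lesssim\theta^2\|u\|,\qquad\|f_2\|_{L^1}\lesssim|a|\eta^2\theta^2\|u\|,
\end{equation}
such that the solutions of \eqref{slow0}--\eqref{bc} correspond bijectively to the continuous solutions of
\begin{equation}\label{slow}
\begin{gathered}
\xi'=V^{-2}p+f_1,\qquad p'=aV^2\xi+f_2,\\
\xi(0)=rp(0)+g_0,\qquad\xi(1)=-rp(1)+g_1 .
\end{gathered}
\end{equation}
For $\epsilon=0$ we take $f_1=f_2=g_0=g_1=0$.
\end{proposition}

\begin{proof}
Given $u$, we solve \eqref{fast} with the first condition in \eqref{bc}. Put $w_\pm=\frac12(\omega\pm\omega'/\mu)$. The equation becomes
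\begin{equation}\label{w}
w_\pm'=\pm\mu(w_\pm-h),\qquad h=\frac{U''}2\,\xi+\frac{\epsilon U''}{2V^2}(w_++w_-)+\frac{U'}{4\mu V}(w_+-w_-),
\end{equation}
and the boundary conditions become
\begin{equation}\label{wbc}
w_-(0)=w_+(0)+\frac{p(0)}{\epsilon m},\qquad w_+(1)=w_-(1)-\frac{p(1)}{\epsilon m}.
\end{equation}
Note that
\begin{equation}\label{hbound}
|h|\lesssim\eta^{-1}\|u\|+\theta(|w_+|+|w_-|),\qquad \|p\|_\infty/|\epsilon m|\lesssim|m|\,\|u\| .
\end{equation}
With $E(x,z)=\exp(-\int_x^z\mu)$, the integral form of \eqref{w} is
\begin{equation}\label{wint}
\begin{aligned}
w_-(z)&=E(0,z)w_-(0)+\int_0^zE(x,z)\mu h\,dx,\\
w_+(z)&=E(z,1)w_+(1)+\int_z^1E(z,x)\mu h\,dx .
\end{aligned}
\end{equation}

Let $s$ be arclength, let $\nu=\frac18\min|\mu|\approx|m|$, and define the weight
\[
W=\eta^{-1}+|m|\big(e^{-\nu s}+e^{-\nu(|\Gamma|-s)}\big).
\]
It varies at exponential rate at most $\nu$, whereas the kernels in \eqref{wint} decay at rate at least $|\mu|/4$ by \eqref{adm}. Both integrals are therefore $\cO(W(z)\|h/W\|_\infty)$. Moreover $|E(0,1)|\le e^{-2\nu}$ is small, and $W\approx|m|$ at the walls. Hence, for a prescribed $h$, the system \eqref{wbc}, \eqref{wint} has a unique solution, and
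\[
\|w_\pm/W\|_\infty\lesssim\|h/W\|_\infty+\|u\| .
\]
By \eqref{hbound}, a Neumann series now solves \eqref{w}--\eqref{wbc} uniquely, analytically in the parameters, with $|w_\pm|\lesssim W\|u\|$.

Since $\theta W\lesssim\eta^{-1}$, estimate \eqref{hbound} improves to $|h|\lesssim\|u\|/\eta$. Then \eqref{wint} gives $|w_+(0)|+|w_-(1)|\lesssim\|u\|/\eta$. By \eqref{wbc},
\[
\epsilon\omega(0)=\frac{p(0)}m+2\epsilon w_+(0),\qquad\epsilon\omega(1)=-\frac{p(1)}m+2\epsilon w_-(1).
\]
So the second condition in \eqref{bc} takes the form stated in \eqref{slow}, with $|g_j|\lesssim|\epsilon|\eta^{-3}\|u\|=\theta^2\|u\|$. Finally, set $f_1=2\epsilon U'\omega/V^3$ and $f_2=a\epsilon\omega$. Their bounds follow from $|\omega|\lesssim W\|u\|$, from the last estimate in \eqref{adm}, and from $\int|m|e^{-\nu s}ds\lesssim1$.
\end{proof}

\begin{lemma}\label{lem-Ray}
If $U$ is inviscid unstable, then for all large $R$ there is a mode whose growth rate is bounded below independently of $R$.
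\end{lemma}

\begin{proof}
Let $c_*$ be an unstable Rayleigh eigenvalue at the wave number $\alpha$. We use (R) with $\eta=1$, $\kappa$ fixed and $c$ near $c_*$, so that $\theta\to0$ as $R\to\infty$. Solve the differential equations in \eqref{slow} with $p(0)=1$ and $\xi(0)=r+g_0$. This is a small perturbation of a Volterra equation. The analytic function $\xi(1)+rp(1)-g_1$ of $c$ therefore converges, uniformly near $c_*$, to the inviscid value of $\xi(1)$. The latter vanishes at $c_*$. It does not vanish identically, because $c^2\xi(1)\to\sinh\alpha/\alpha$ as $c\to i\infty$. Hurwitz's theorem concludes the proof.
\end{proof}

\section{Rayleigh equation near the zeros of the profile}\label{sec-Ray}

In Sections \ref{sec-Ray} and \ref{sec-slow}, $\eta$ and $\theta$ are small. On the $k$th cell, the Rayleigh solutions for $a=0$ are $V$ and $VS$, where
\[
S(z)=\int_{y_k}^zV^{-2}.
\]
To the node $z_j$ we attach the number
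\[
Z_j=\int_{y_j}^{y_{j+1}}V^{-2}+r\,\mathbf 1_{j\in\{0,n\}} .
\]

\begin{lemma}\label{lem-S}
We have $|S|\lesssim|V|^{-2}$ on the intervals around degenerate components, and $|S|\lesssim|V|^{-1}$ elsewhere. If the wall in question is simple, then
\[
Z_0=-\frac1{\lambda_0c}+r+L_0,\qquad Z_n=\frac1{\lambda_1c}+r+L_1,
\]
where, for constants $B_0,B_1$,
\[
L_j=(-1)^j\frac{U''(j)}{\lambda_j^3}\log(-ic)+B_j+\cO(\eta|\log\eta|),\qquad j=0,1 .
\]
If $U>0$ on $(0,1)$, then $\I B_j=-(-1)^j\pi U''(j)/(2\lambda_j^3)$.
\end{lemma}

\begin{proof}
Near a simple zero $z_*$, let $\lambda=U'(z_*)$ and $b=U''(z_*)/\lambda^3$. In the variable $\tau=U(z)$ we have $dz=(\lambda^{-1}-b\tau+\tau^2q(\tau))\,d\tau$, where $q$ is bounded, and real for real $\tau$. A primitive of $V^{-2}$ along $\Gamma$ is
\begin{equation}\label{prim}
-\frac{\lambda^{-1}-bc}{V}-b\log(iV)+\int^{U}\frac{\tau^2q(\tau)}{(\tau-c)^2}\,d\tau .
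\end{equation}
By \eqref{adm}, $\tau^2/(\tau-c)^2=1+\cO(\eta/(|\tau|+\eta))$. So the last integral is bounded, and it differs from $\int q$ by $\cO(\eta|\log\eta|)$.

Thus \eqref{prim} is $\cO(1/|V|)$. The integral of $V^{-2}$ across the whole interval around an interior simple zero equals a constant plus $\cO(\eta|\log\eta|)$. Evaluating \eqref{prim} at a wall, where $V=-c$, gives the expansions of $Z_0$ and $Z_n$. If $U>0$ inside, the only nonreal contribution to $B_j$ comes from $\log(iU)$ at the inner endpoint of the interval around the wall. Its imaginary part is $\pi/2$.

Finally, near a degenerate component $|U|$ increases away from the node. Since $|V|\approx|U|+\eta$, we get $|S(z)|\lesssim1+|V(z)|^{-2}$.
\end{proof}

The next lemma shows that a degenerate zero nearly decouples the cells on its two sides. It also provides a sign.

\begin{lemma}\label{lem-deg}
In the setting {\rm(R)}, a degenerate node satisfies $\I(-cZ_j)\gtrsim\eta^{-1/2}$. In particular $|Z_j^{-1}|\lesssim\eta^{3/2}$.
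\end{lemma}

\begin{proof}
Let $J$ be the degenerate component and $\mathcal N$ the interval around it. Define $\rho=1$ on $J$ and $\rho=UU''/U'^2\ge0$ on $\mathcal N\setminus J$. Then $-cV^{-2}=\rho/V$ on $J$, while on $\mathcal N\setminus J$
\[
-\frac c{V^2}=\frac\rho V+\Big(\frac U{U'V}\Big)'.
\]
By convexity, $|U/U'|$ is at most the distance to $J$, so no boundary term arises at $J$. The boundary terms at $\partial\mathcal N\setminus J$ are bounded. By Lemma \ref{lem-S} and its proof, so is the rest of $cZ_j$. Consequently
\[
\I(-cZ_j)=\I c\int_{\mathcal N}\frac\rho{|V|^2}+\cO(1).
\]
It suffices to show that the integral of $\rho$ over $\mathcal N\cap\{|U|\le\eta\}$ is $\gtrsim\eta^{1/2}$.

This is clear if $J$ has positive length. Otherwise, let $t$ be the distance to $J$ on one side, and suppose that $U>0$ there. Regard $U$ as a function of $t$ and define $t_1$ by $U(t_1)=\eta$. If $U''(0)\ne0$, then $\rho\to1/2$ as $t\to0$ and $t_1\approx\eta^{1/2}$, as required. If $U''(0)=0$, we write
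\[
\int_0^{t_1}\rho=t_1-\frac{U(t_1)}{U'(t_1)}=\int_0^{t_1}\Big(1-\frac{U'(t)}{U'(t_1)}\Big)dt .
\]
Here $U'(t)\le Ct^2$ and $U'(t_1)\ge\eta/t_1\ge\eta$. The integrand is nonnegative, and it is at least $1/2$ for $t\le(\eta/2C)^{1/2}$. This range lies in $[0,t_1)$ since $U'$ is nondecreasing.
\end{proof}

\section{Construction of the slow modes}\label{sec-slow}

Let $\Lambda_k=\lambda_0\mathbf 1_{k=1}-\lambda_1\mathbf 1_{k=n}$ and $\Xi_k=\lambda_0^2\mathbf 1_{k=1}+\lambda_1^2\mathbf 1_{k=n}$.

\begin{proposition}\label{prop-M}
There is an $n\times n$ matrix $\cM$, analytic in the parameters, whose kernel is isomorphic to the space of solutions of \eqref{slow}. It satisfies
\begin{equation}\label{M}
\cM=\operatorname{diag}\Big(aI_k-\Lambda_kc+\frac{\Xi_k}m\Big)+\cO(\eta^{3/2}+\eta\theta^2).
\end{equation}
If there is no degenerate node, then $n=1$ and
\begin{equation}\label{M1}
\cM=aI-\Lambda c+\frac\Xi m-c^2L(c)+\cO(\eta|a|+\eta\theta^2+\eta^3\log^2\eta),
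\end{equation}
where
\[
L=\lambda_0^2L_0+\lambda_1^2L_1=\gamma\log(-ic)+B+\cO(\eta|\log\eta|),\qquad B=\lambda_0^2B_0+\lambda_1^2B_1 .
\]
\end{proposition}

\begin{proof}
{\bf Solving on the half-cells.} We prescribe $\zeta_k=\xi(y_k)$ for $1\le k\le n$ and $p_j=p(z_j)$ for $0\le j\le n$. Put
\[
N=\max|\zeta_k|+\eta^{-1}\max|p_j|,\qquad F=aV^2\xi+f_2 .
\]
On the half-cell joining $z_j$ to $y_k$, the differential equations in \eqref{slow} are equivalent to
\begin{equation}\label{int}
\begin{aligned}
p(z)&=p_j+\int_{z_j}^zF,\\
\xi(z)&=\zeta_k+p_jS(z)+S(z)\int_{z_j}^zF+\int_z^{y_k}SF+\int_{y_k}^zf_1 .
\end{aligned}
\end{equation}
We write this as $u=u^0+\mathcal Eu$ in $X$, with $u^0=(\zeta_k+p_jS,\,p_j)$. Since $|VS|\lesssim1/\eta$, we have $\|u^0\|\lesssim N$.

Lemma \ref{lem-S} and the monotonicity of $|U|$ near degenerate nodes give
\[
|S(z)|\int_{[z_j,z]}|V|+\int_{[z,y_k]}|SV|\lesssim\frac1{|V(z)|}.
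\]
Together with \eqref{fg} and $|S|\lesssim\eta^{-2}$, this shows that $(\tilde\xi,\tilde p)=\mathcal Eu$ obeys
\[
\|V\tilde\xi\|_\infty\lesssim(|a|+\theta^2)\|u\|,\qquad\eta^{-1}\|\tilde p\|_\infty\lesssim\|V\xi\|_\infty+\theta^2\|u\| .
\]
Hence $\|\mathcal E\|\lesssim1$ and $\|\mathcal E^2\|\lesssim\eta+\theta^2$. So \eqref{int} has a unique solution, which is analytic in the parameters and satisfies
\begin{equation}\label{xi}
\|u\|\lesssim N,\qquad|\xi-\zeta_k-p_jS|\lesssim(|a|+\theta^2)N/|V| .
\end{equation}

{\bf Matching.} Set $\zeta_0=\zeta_{n+1}=0$. By \eqref{int}, the continuity of $\xi$ at the interior nodes and the two boundary conditions read
\begin{equation}\label{node}
\zeta_{j+1}-\zeta_j=Z_jp_j+e_j,\qquad0\le j\le n .
\end{equation}
The term $e_j$ collects the integrals of $SF$ and $f_1$ over the adjacent half-cells and, at a wall, $g_0$ or $g_1$. The integral of $|SV|$ over such a half-cell is $\cO(1)$ for a simple node and $\cO(1/\eta)$ for a degenerate one. Using Lemmas \ref{lem-S} and \ref{lem-deg} for $Z_j$, we obtain
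\begin{equation}\label{ej}
\begin{aligned}
&|e_j|\lesssim(|a|+\theta^2)N,&&|Z_j^{-1}|\lesssim\eta&&\text{at a simple node},\\
&|e_j|\lesssim(|a|/\eta+\theta^2)N,&&|Z_j^{-1}|\lesssim\eta^{3/2}&&\text{at a degenerate node}.
\end{aligned}
\end{equation}
By \eqref{xi} and $|V^2S|\lesssim1$, the continuity of $p$ at $y_k$ reads
\begin{equation}\label{cell}
p_k-p_{k-1}=\int_{z_{k-1}}^{z_k}F=a(I_k\zeta_k+d_k),\qquad|d_k|\lesssim(\eta+\theta^2)N .
\end{equation}

By \eqref{ej}, $|Z_j^{-1}e_j|/\eta\lesssim(\eta^{1/2}+\theta^2)N$. Therefore \eqref{node} determines the $p_j$ as linear functions of $\zeta$, and $N\lesssim|\zeta|$. We define
\[
(\cM\zeta)_k=a(I_k\zeta_k+d_k)+p_{k-1}-p_k .
\]
At a degenerate node, $p_j=\cO(\eta^{3/2})|\zeta|$. At a simple wall, Lemma \ref{lem-S} gives
\[
Z_0^{-1}=-\lambda_0c+\frac{\lambda_0^2}m-\lambda_0^2c^2L_0+\cO(\eta\theta^2+\eta^3\log^2\eta),
\]
and the same formula holds for $Z_n^{-1}$ with $(\lambda_0,L_0)$ replaced by $(-\lambda_1,L_1)$. Inserting $p_0=Z_0^{-1}(\zeta_1-e_0)$ and $p_n=-Z_n^{-1}(\zeta_n+e_n)$ yields \eqref{M} and \eqref{M1}.
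\end{proof}

\section{Study of the dispersion relation}\label{sec-disp}

We now solve $\det\cM=0$. For a small $\eta_0$, let
\[
\Sigma=\{c:\ 0<|c|<\eta_0,\ |\arg(-ic)|<5\pi/12\}.
\]
The map $c\mapsto(-ic)^{6/5}$ sends $\Sigma$ onto a half-disc. Harnack's inequality in a disc tangent to its diameter at $0$ shows that a positive harmonic function on $\Sigma$ is bounded below by a multiple of $|c|^{6/5}$ on the imaginary axis near $0$. In particular,
\begin{equation}\label{Harnack}
\text{no positive harmonic function on $\Sigma$ is }\cO(|c|^{5/4}).
\end{equation}

\subsection{Two degenerate nodes}

\begin{lemma}\label{lem-two}
If there are at least two degenerate nodes, then $U$ is inviscid unstable.
\end{lemma}

\begin{proof}
We use (R) with $\epsilon=0$, $c\in\Sigma$, $\eta=|c|$ and $\kappa$ fixed. Some cell has two degenerate endpoints, and $\Lambda_k=0$ for that cell. On the circle $|a|=\eta^{5/4}$, all the diagonal entries in \eqref{M} are $\gtrsim\eta^{5/4}$ in modulus, so they dominate the error. By Rouch\'e's theorem, $\det\cM$ has exactly $q=\#\{k:\Lambda_k=0\}\ge1$ zeros $a_1(c),\dots,a_q(c)$ inside this circle.

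We claim that none of them lies in $(-\infty,0]$. Suppose that $a\le0$ is such a zero, and take $\zeta\in\ker\cM$ with $|\zeta|=1$. Multiply \eqref{node} by $\bar p_j$, sum by parts and use \eqref{cell}. Since $|e_jp_j|\lesssim|a|\eta^{1/2}$ by \eqref{ej}, we get
\[
\sum_jZ_j|p_j|^2=-a\Big(\sum_kI_k|\zeta_k|^2+\cO(\eta^{1/2})\Big).
\]
Multiplying by $-c$ and taking imaginary parts gives
\begin{equation}\label{energy}
\sum_j\I(-cZ_j)\,|p_j|^2\le-C^{-1}|a|\eta .
\end{equation}
At degenerate nodes, $\I(-cZ_j)\gtrsim\eta^{-1/2}$. If $z_0$ is simple, then $\I(-cZ_0)=\cO(\eta|\log\eta|)$, the node $z_1$ is degenerate, and $|p_0|\le|p_1|+C|a|$ by \eqref{cell}. The other wall is treated in the same way. Thus \eqref{energy} implies
\[
\sum_{z_j\text{ degenerate}}|p_j|^2+|a|\eta\lesssim a^2\eta|\log\eta| .
\]
As $|a|<\eta^{5/4}$, this forces $a=0$. Then all the $p_j$ and $e_j$ vanish, and \eqref{node} gives $\zeta=0$. This contradiction proves the claim.

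If $U$ were not inviscid unstable, no $a_l(c)$ would be positive either, so none would be real. The sum of the zeros in the upper half-plane would then be analytic in $c$, being locally a contour integral, and likewise for the lower half-plane. So $\sum_l|\I a_l(c)|$ would be a positive harmonic function on $\Sigma$, bounded by $q|c|^{5/4}$. This contradicts \eqref{Harnack}.
\end{proof}

\subsection{Equal wall shears}

\begin{lemma}\label{lem-equal}
Assume that there is no degenerate node and that $\Lambda=0$. Then either $U$ is inviscid unstable, or for all large $R$ there is a mode with growth rate $R^{-9/25+o(1)}$.
\end{lemma}

\begin{proof}
Suppose first that $\gamma=B=0$. For $\epsilon=0$, $c\in\Sigma$ and $\eta=|c|$, formula \eqref{M1} becomes
\[
\cM=aI(1+\cO(\eta))+\cO(\eta^3\log^2\eta).
\]
So $\cM$ has a unique zero $a(c)$ in $|a|<\eta^{5/2}$, and it is analytic in $c$. It vanishes exactly when $\int_0^1V^{-2}=0$. This integral is analytic for $\I c>0$ and behaves like $c^{-2}$ at infinity, so $a(c)\not\equiv0$. Since $a(c)\to0$ as $c\to0$, the map $a$ is nonconstant, hence open. If it omitted $(0,\infty)$, it would omit $[0,\infty)$, and $\R\sqrt{-a(c)}$ would contradict \eqref{Harnack}. Hence $U$ is inviscid unstable.

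Suppose now that $(\gamma,B)\ne(0,0)$. Take $\alpha=R^{-1/5}$ and choose $\eta\to0$ such that
\[
\eta^{5/2}\,|\gamma\log\eta+B|=\Xi\,(\alpha R)^{-1/2}.
\]
Then $\eta=R^{-4/25+o(1)}$, $a=o(\eta^2)$ and $\theta\lesssim\eta|\log\eta|$. Put $c=i\eta\hat c$. By \eqref{M1}, locally uniformly in $\R\hat c>0$,
\[
\frac{\cM}{\eta^2|\gamma\log\eta+B|}\longrightarrow\hat c^{-1/2}+\sigma\hat c^2,\qquad\sigma=\lim_{\eta\to0}\frac{\gamma\log\eta+B}{|\gamma\log\eta+B|}.
\]
Write $-1/\sigma=e^{i\varphi}$ with $|\varphi|\le\pi$. The limit vanishes at $\hat c=e^{2i\varphi/5}$, which has positive real part. Hurwitz's theorem gives an eigenvalue with $\I c\approx\eta$. Its growth rate $\alpha\I c-\alpha^2/R$ is $R^{-9/25+o(1)}$.
\end{proof}

\subsection{Tollmien--Schlichting waves}

In the remaining cases there is exactly one degenerate node, or there is none and $\Lambda\ne0$. Then $n\le2$, and $\Lambda_k\neq0$, $\Xi_k>0$ for every $k$.

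\begin{lemma}\label{lem-TS}
In these cases, let $K$ be large and let $\alpha_0=R^{-1/7}(\log R)^K$. For all large $R$ there is a real $\alpha=\alpha_0(1+o(1))$ and a mode with growth rate at least $C^{-1}(\alpha_0R)^{-1/2}$.
\end{lemma}

\begin{proof}
For real $\alpha$, the symmetry $(U,c,\phi)\mapsto(-U,-\bar c,\bar\phi)$ preserves the growth rate, so we may assume $\Lambda_1>0$. Put
\[
s_k=\frac{I_k}{\Lambda_k},\qquad\eta=\alpha_0^2,\qquad\delta=\frac1{\log R},\qquad\theta_0=(\alpha_0^7R)^{-1/2}=\delta^{7K/2},
\]
and write
\[
\alpha^2=\eta(1+\hat a),\qquad c=s_1\eta(1+\hat c),\qquad|\hat a|,|\hat c|\le2\delta .
\]
With $R$ fixed, let $\mathcal V$ be the set of $(\hat a,\hat c)$ for which $c$ is an eigenvalue. It is the zero set of a holomorphic function, namely the determinant of $(\phi(1),\phi'(1))$ over a basis of solutions of \eqref{OS2} with $\phi(0)=\phi'(0)=0$.

\medskip
{\bf The spectrum away from the real axis.} When $\I\hat c\ge\delta^4$, the setting (R) applies with $\kappa=\delta^5$ and $\theta=\theta_0(1+o(1))$. Divide the $k$th row of \eqref{M} by $\Lambda_ks_1\eta$. The error becomes at most $\delta^{-C}(\alpha_0+\theta_0^2)$, which is $o(\theta_0)$ if $K$ is large. We obtain the matrix
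\[
\operatorname{diag}\Big(\frac{s_k}{s_1}(1+\hat a)-(1+\hat c)+\theta_0b_ke^{i\pi/4}\Big)+o(\theta_0),\qquad b_k=\frac{\Xi_k}{\Lambda_ks_1^{3/2}},
\]
with $b_1>0$. A diagonal entry with $s_k\ne s_1$ stays away from zero. Two consequences follow, with a constant $C_1$ independent of $R$.
\begin{itemize}
\item[(i)] If $(\hat a,\hat c)\in\mathcal V$ and $\I\hat c\ge\delta^4$, then $|\hat c-\hat a|\le C_1\theta_0$.
\item[(ii)] There is a point of $\mathcal V$ with $\hat a=2i\delta^4$ and $\I(\hat c-\hat a)\ge b_1\theta_0/2$.
\end{itemize}
For (ii), apply Rouch\'e's theorem on the circle $|\hat c-\hat a-\theta_0b_1e^{i\pi/4}|=\varrho\theta_0$. Here $\varrho>0$ is a small constant, chosen so that all diagonal entries are of size at least a constant times $\theta_0$ on the circle.

\medskip
{\bf Return to real wave numbers.} Let $Y=\delta^3$ and $b=b_1/4$. Consider the box
\[
Q=\{|\R\hat a|\le\delta,\ \ 0\le\I\hat a\le Y,\ \ |\R\hat c|\le\delta,\ \ b\theta_0\le\I\hat c\le2Y\}.
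\]
The harmonic function $P(w)=\theta_0^2\R\cosh(w/2Y)$ is positive for $0\le\I w\le2Y$. If in addition $|\R w|=\delta$, then $P\ge\frac14\theta_0^2e^{1/(2\delta^2)}\ge1$. Define
\[
\Phi=\I\hat c-b\theta_0-\Big(1+\frac{C_1\theta_0}Y\Big)\I\hat a-P(\hat a)-P(\hat c).
\]
This is the real part of a holomorphic function. The point given by (ii) lies in $Q$, and there
\[
\Phi\ge b\theta_0-2C_1\delta\theta_0-\cO(\theta_0^2)>0 .
\]
By the maximum principle on analytic sets \cite{Chirka}, the maximum of $\Phi$ over $\mathcal V\cap Q$ is attained on $\partial Q$. So $\Phi>0$ at some point of $\mathcal V\cap\partial Q$. We examine the faces.
\begin{itemize}
\item If $|\R\hat a|=\delta$ or $|\R\hat c|=\delta$, then $\Phi\le2Y-1<0$.
\item If $\I\hat c=b\theta_0$, then $\Phi<0$.
\item The face $\I\hat c=2Y$ does not meet $\mathcal V$, by (i).
\item If $\I\hat a=Y$, then $\I\hat c\le Y+C_1\theta_0$ on $\mathcal V$ by (i), and so $\Phi<0$.
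\end{itemize}
Only the face $\I\hat a=0$ remains. Thus there is an eigenvalue with $\alpha$ real and $\I\hat c\ge b\theta_0$. Its growth rate is at least $s_1b\,\alpha\eta\theta_0-\alpha^2/R$, and $\alpha_0\eta\theta_0=(\alpha_0R)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Lemmas \ref{lem-two}, \ref{lem-equal} and \ref{lem-TS} cover all profiles. The growth rate is at least a constant in the inviscid unstable case, by Lemma \ref{lem-Ray}. It is $R^{-9/25+o(1)}$ in the other case of Lemma \ref{lem-equal}, and $9/25<3/7$. In Lemma \ref{lem-TS} it is at least $C^{-1}R^{-3/7}(\log R)^{-K/2}$.
\end{proof}

\subsection{The unstable band}

\begin{proof}[Proof of Theorem \ref{thm-band}]
By the symmetry used above, we may assume $\Lambda>0$. We use (C) with $\eta=\alpha^2$. Then $\theta=(\alpha^7R)^{-1/2}$ and $\eta$ are small if $A$ is large. Let $c_0=aI/\Lambda$. By \eqref{M1},
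\[
\cM=\Lambda(c_0-c)+\cO(\eta(\theta+\alpha))\qquad\text{for }|c-c_0|\le\kappa c_0/2 .
\]
Rouch\'e's theorem gives a zero $c=c_0(1+\cO(\theta+\alpha))$. Since $\gamma$ is real, at this zero
\begin{align*}
\I\frac1m&=\frac{1+\cO(\theta+\alpha)}{\sqrt{2\alpha Rc_0}},\\
\I(c^2L)&=c_0^2\Big(\I B-\frac{\pi\gamma}2\Big)+\cO\big(\eta^2|\log\eta|(\theta+\alpha)\big).
\end{align*}
We take the imaginary part of \eqref{M1} and note that $(\alpha Rc_0)^{-1/2}\approx\eta\theta$. This gives
\begin{equation}\label{imc}
\Lambda\I c=\frac{\Xi\,(1+\cO(\theta+\alpha))}{\sqrt{2\alpha Rc_0}}+c_0^2\Big(\frac{\pi\gamma}2-\I B\Big)+\I T+o(\eta^2),
\end{equation}
where
\[
T=ad_1-Z_0^{-1}e_0+Z_1^{-1}e_1=\cO(\eta^2+\eta\theta^2)
\]
is computed with $\zeta_1=1$. The shift of $c$ changes the growth rate by $\alpha^2/R=\alpha^9\theta^2$, which is negligible. This proves \eqref{rate}. For $\alpha\le A^{-1}R^{-1/11}$ we have $\alpha^5\sqrt{\alpha R}\le A^{-11/2}$, so the first term in \eqref{rate} dominates.

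Assume finally that $U>0$ on $(0,1)$. Then $\I B=-\pi\gamma/2$ by Lemma \ref{lem-S}, so the second term in \eqref{imc} is $\pi\gamma c_0^2$. It remains to show that
\begin{equation}\label{imT}
\I T=o(\eta^2)+\cO(\eta^2\theta+\eta\theta^2).
\end{equation}
Here $|VS|\lesssim1$, so \eqref{xi} gives $\xi=1+\cO((\eta+\theta^2)/|V|)$. Inserting this in \eqref{int}, we find on the half-cell ending at $z_j$
\[
\xi=1+p_jS+a\Big(S\int_{z_j}^zV^2+\int_z^{y_1}SV^2\Big)+\cO\Big(\frac{\eta^2+\theta^2}{|V|}\Big),
\]
and $e_j=\pm a\int_{z_j}^{y_1}SV^2+\cO(\eta^2+\theta^2)$. Moreover $p_j$ and $(-1)^jZ_j^{-1}$ both equal $-\lambda_jc_0+\cO(\eta(\theta+\alpha))$, and $\int V^2=I-2c\int U+c^2$. Therefore
\[
T=q_1ac_0+q_2a^2+\cO(\eta^2(\theta+\alpha)+\eta\theta^2),
\]
where $q_1,q_2$ are fixed real linear combinations of iterated integrals of $U$, $V^2$ and $V^2S$ along $\Gamma$. The integrands are bounded. As $c\to0$, the integrals converge to the same expressions with $V$ replaced by $U$ and $S$ by $\int_{y_1}^zU^{-2}$. Since $U$ has no interior zero, Cauchy's theorem moves these limits to the real segment, where they are real. This proves \eqref{imT}, and the theorem follows.
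\end{proof}

\end{document}
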